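\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{a4wide}

\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}

\title{Non Demolition Measurement and Gaussian Optimality for Bosonic States and Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The entanglement of formation of a bosonic Gaussian state and the classical capacity of a Gaussian channel are both given by an optimization over all ensembles of pure states. A long standing conjecture asserts that Gaussian ensembles are optimal. We prove it for any number of modes, with no symmetry assumption and no energy threshold. We also prove additivity when a Gaussian state or channel is combined with an arbitrary one. The entanglement cost of every Gaussian state and the energy constrained classical capacity of every Gaussian channel are thus given by finite dimensional formulas. The proof uses a continuous Quantum Non Demolition measurement of two observables, one for each party. When its strength is the inverse of their covariance matrix, this measurement creates no entanglement on average, to first order in time. The optimality of Gaussian measurements for the quantum discord of Gaussian states is obtained as well.
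\end{abstract}

\section*{Introduction}

Most states of light produced in the laboratory are Gaussian, and so are the usual models of fibers, amplifiers and squeezers \cite{HolBook,Ser}. These objects are described by finite matrices. Two of their basic operational quantities are nevertheless difficult to compute. One is the amount of entanglement needed to prepare a Gaussian state. The other is the rate at which a Gaussian channel transmits classical information. In both cases an average entropy has to be minimized over all decompositions of a state into pure states, Gaussian or not. The result must then be regularized over many copies, since additivity fails for general states and channels \cite{Has}.

It has long been expected that Gaussian decompositions are optimal and that no regularization is needed. For channels the question goes back to Holevo and Werner \cite{HW}. It was answered for pure loss in \cite{loss}, and for gauge covariant and contravariant (phase insensitive) channels in \cite{GGCH,GHG}. These results extend to some phase sensitive situations when the input energy exceeds a threshold \cite{Sch,HolThr}. For states, the Gaussian entanglement of formation was introduced in \cite{WGKWC}, and its equality with the true entanglement of formation is Problem 29 of the list \cite{KW}. Equality was proved for symmetric two mode states in \cite{GWKWC} and for a further family in \cite{GGCH}. General two mode states are the subject of \cite{MM,AA} and of the recent preprint \cite{Ade}. To our knowledge, both questions were open for general multimode states and channels.

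In this article we answer both. Let $\rho$ be a Gaussian state with covariance matrix $V$, shared in any way between two parties. We show that its entanglement of formation and its entanglement cost are equal to
$$E_G(V)=\min\{s(\Gamma):\ \Gamma\leq V\},$$
where $\Gamma$ runs over covariance matrices of pure Gaussian states and $s(\Gamma)$ is the corresponding entanglement entropy. We actually prove the stronger inequality
$$E_F(\rho_{AA'BB'})\geq E_G(V_{AB})+E_F(\rho_{A'B'}),$$
in which the state need not be Gaussian and the systems $A'$, $B'$ are arbitrary. It yields a single letter formula for the classical capacity of every Gaussian channel. It also shows that Gaussian measurements are optimal for the discord of every Gaussian state. None of the earlier optimality results is used.

The method comes from the theory of Quantum Non Demolition (QND) measurement. Benoist and Pellegrini \cite{BP}, following the discrete time work \cite{BB}, prove that continuous QND trajectories collapse onto pointer states. They identify these states as the only ones where the mean increments of a monotone quantity can vanish. They then show, by a martingale change of measure, that the diffusive record is a Brownian motion whose constant drift is determined by the limit pointer. We take this representation as the definition of the measurement, and we use collapse as a variational tool, with pure Gaussian states in the role of pointer states. We measure a minimizer of entanglement plus quadratic energy. If its covariance matrix is not that of a pure Gaussian state, one of finitely many QND measurements, followed by a displacement, lowers this sum on average.

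The difficulty is that the measurements are not local, so they could create entanglement. We show that, to first order in time, they do not when the strength is the inverse of the covariance matrix. This normalization is the one of Eldan's stochastic localization \cite{Eld}. Two other known devices are used. The second variations of the entropy in directions $\eta$ and $i\eta$ are compared, as in Gour and Friedland \cite{GF}. Uniqueness of the optimizer is obtained by rotating two copies, as in Lieb \cite{Lieb} and Geng and Nair \cite{GN}.
\bigskip

There are three sections. Section 1 deals with an arbitrary bipartite system and bounds the entanglement along a QND trajectory. In Section 2 we turn to bosonic systems, prove that the minimizers are Gaussian and derive a dual formula for $E_G$. Section 3 contains the results on entanglement of formation, classical capacity and discord.

\section{Entanglement along non demolition trajectories}

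\subsection{Measurement model}

All Hilbert spaces are separable. The von Neumann entropy $S(\rho)=-\Tr[\rho\ln\rho]\in[0,\infty]$ is concave and lower semicontinuous for the trace norm $\|\cdot\|_1$. The entanglement entropy of a unit vector $\psi\in\cH_A\otimes\cH_B$ is
$$\cE(\psi)=S(\Tr_B|\psi\rangle\langle\psi|)=S(\Tr_A|\psi\rangle\langle\psi|).$$

Let $\xi=(\xi_1,\ldots,\xi_k)$ be self-adjoint operators with commuting spectral projections. Let $\gamma_t$ be the centered Gaussian law on $\RR^k$ with covariance $tI$. For $t>0$ and $y\in\RR^k$ we put
\begin{equation}\label{eq:M}
M_t(y)=\exp\Big(\frac12\,y\cdot\xi-\frac t4|\xi|^2\Big).
\end{equation}
This operator is injective and its norm is at most $e^{|y|^2/4t}$.

\begin{definition}
Let $\psi$ be a unit vector and let $\mu$ be the joint spectral measure of $\xi$ in $\psi$. Let $\Upsilon$ have law $\mu$ and let $(W(t))$ be an independent Brownian motion in $\RR^k$. The record and the trajectory of the QND measurement of $\xi$ are
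$$y(t)=t\Upsilon+W(t),\qquad \psi(t)=\frac{M_t(y(t))\psi}{\|M_t(y(t))\psi\|},\qquad\psi(0)=\psi.$$
\end{definition}

In finite dimension this is the diffusive trajectory of \cite{BP}, with no Hamiltonian and with measurement operators $\xi_a/2$, and $\Upsilon$ is the value of $\xi$ in the limit $t\to\infty$. The present form has the advantage of making sense for unbounded observables.

If $\xi$ is replaced by a point $u\in\RR^k$, then $M_t(y)^2\gamma_t(dy)$ is the Gaussian law with mean $tu$ and covariance $tI$. Hence the law of $y(t)$ is $\|M_t(y)\psi\|^2\gamma_t(dy)$ and, in the weak sense,
\begin{equation}\label{eq:moments}
\int M_t^2\,d\gamma_t=1,\quad \int (y_a-t\xi_a)M_t^2\,d\gamma_t=0,\quad \int (y_a-t\xi_a)(y_b-t\xi_b)M_t^2\,d\gamma_t=t\delta_{ab}.
\end{equation}
With $\Phi(v)=\|v\|^2\cE(v/\|v\|)$, the change of measure gives
\begin{equation}\label{eq:change}
\EE[\cE(\psi(t))]=\int\Phi(M_t(y)\psi)\,\gamma_t(dy).
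\end{equation}

\begin{definition}
We call $\xi=(\xi_1,\xi_2)$ a local pair if it is the image, under an invertible real $2\times2$ matrix, of $(X\otimes 1,1\otimes Y)$, with $X$ self-adjoint on $\cH_A$ and $Y$ self-adjoint on $\cH_B$.

A family $\xi$ is normalized in $\psi$ if $\psi$ is in the domain of each $\xi_a$, $\langle\psi,\xi_a\psi\rangle=0$ and $\langle\xi_a\psi,\xi_b\psi\rangle=\delta_{ab}$.
\end{definition}

For a local pair, $|\xi|^2$ contains in general a term $X\otimes Y$. The measurement is then not a local operation, and its effect on entanglement has to be computed.

\subsection{Entanglement drift}

In this subsection $\cH_A$ and $\cH_B$ have the same finite dimension and $\xi$ is a local pair. We identify vectors of $\cH_A\otimes\cH_B$ with square matrices, so that
$$\Phi(v)=-\Tr[vv^*\ln vv^*]+\Tr[vv^*]\ln\Tr[vv^*].$$
This function is smooth on invertible matrices. We write $\Phi'_v(\eta)$ and $\Phi''_v(\eta)$ for the first two derivatives at $0$ of $r\mapsto\Phi(v+r\eta)$, $r\in\RR$.

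Let $\phi=\sum_is_i\,e_i\otimes f_i$ be the Schmidt decomposition of a unit vector, with all $s_i>0$. We set
$$\theta_{ij}=\ln(s_i/s_j),\qquad k_{ij}=\cosh\theta_{ij},\qquad b_{ij}=\frac{\theta_{ij}}{\sinh\theta_{ij}}\in(0,1],$$
with $b_{ij}=1$ when $\theta_{ij}=0$. For $u\in\RR^2$, let $\eta^u_{ij}$ be the coordinates of $(u\cdot\xi-\langle\phi,u\cdot\xi\,\phi\rangle)\phi$ in the basis $(e_i\otimes f_j)$. We define two real symmetric $2\times2$ matrices by
\begin{equation}\label{eq:CQ}
u^TC_\phi u=\sum_{i,j}|\eta^u_{ij}|^2,\qquad u^TQ_\phi u=\sum_{i,j}b_{ij}\re(\eta^u_{ij}\eta^u_{ji}).
\end{equation}
The first one is the covariance matrix of $\xi$ in $\phi$, and we keep the notation $C_\phi$ for this matrix whatever the Schmidt rank or the dimension. The second one gives the drift of the entanglement.

\begin{lem}\label{lem:drift}
Put $v=M_t(y)\psi$ and $\phi=v/\|v\|$. At every point $(t,y)$ where $v$ is invertible,
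$$\Big(\partial_t+\frac12\Delta_y\Big)\Phi(v)=-\frac12\|v\|^2\Tr Q_\phi.$$
\end{lem}

\begin{proof}
We have $\partial_{y_a}v=\frac12\xi_av$ and $\partial_tv=-\frac14\sum_a\xi_a^2v$. The left hand side is therefore
$$\frac18\sum_a\big[\Phi_v''(\xi_av)-\Phi'_v(\xi_a^2v)\big].$$
The unitary $e^{ir\xi_a}$ is a tensor product, so $\Phi(e^{ir\xi_a}v)$ does not depend on $r$. Differentiating twice gives $\Phi'_v(\xi_a^2v)=\Phi''_v(i\xi_av)$. Thus
\begin{equation}\label{eq:generator}
\Big(\partial_t+\frac12\Delta_y\Big)\Phi(v)=\frac18\sum_a\big[\Phi_v''(\xi_av)-\Phi''_v(i\xi_av)\big].
\end{equation}
The right hand side is homogeneous of degree two in $v$, so we may compute it at $v=\phi=\mathrm{diag}(s_i)$. Put $\eta=\xi_a\phi$, $m=\langle\phi,\eta\rangle\in\RR$ and $P=\eta\phi^*$, so that $P_{ij}=\eta_{ij}s_j$. Then
$$(\phi+r\eta)(\phi+r\eta)^*=\phi\phi^*+r(P+P^*)+r^2\eta\eta^*.$$
Replacing $\eta$ by $i\eta$ turns $P+P^*$ into $i(P-P^*)$ and leaves $\eta\eta^*$ unchanged. The second derivative of $\sigma\mapsto\Tr[\sigma\ln\sigma]$ at $\mathrm{diag}(s_i^2)$ in a Hermitian direction $Z$ is
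$$\sum_{i,j}\frac{\ln s_i^2-\ln s_j^2}{s_i^2-s_j^2}|Z_{ij}|^2=\sum_{i,j}\frac{b_{ij}}{s_is_j}|Z_{ij}|^2.$$
Moreover $|P_{ij}+\overline{P_{ji}}|^2-|P_{ij}-\overline{P_{ji}}|^2=4s_is_j\re(\eta_{ij}\eta_{ji})$, $\Tr[P+P^*]=2m$ and $\Tr[P-P^*]=0$. We obtain
$$\Phi''_\phi(\eta)-\Phi''_\phi(i\eta)=-4\Big(\sum_{i,j}b_{ij}\re(\eta_{ij}\eta_{ji})-m^2\Big).$$
Since $b_{ii}=1$, $\sum_is_i\eta_{ii}=m$ and $\sum_is_i^2=1$, subtracting $m^2$ amounts to replacing $\eta$ by $\eta-m\phi$ in the sum. The right hand side is thus $-4(Q_\phi)_{aa}$, and \eqref{eq:generator} gives the result.
\end{proof}

The matrix $Q_\phi$ is not positive in general. The next lemma, on which the whole article rests, shows that its trace relative to the covariance is nonnegative.

\begin{lem}\label{lem:key}
If $C_\phi$ is invertible, then $\Tr[C_\phi^{-1}Q_\phi]\geq0$. In all cases,
$$\Tr Q_\phi\geq-\|C_\phi-I\|_1.$$
\end{lem}

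\begin{proof}
We drop the index $\phi$. An invertible linear change of $\xi$ acts on $C$ and $Q$ by the same congruence and preserves $\Tr[C^{-1}Q]$. For the first claim we can therefore take $\xi=(X\otimes1,1\otimes Y)$, with $X$ and $Y$ of mean zero in $\phi$. The matrices $X_{ij}=\langle e_i,Xe_j\rangle$ and $Y_{ij}=\langle f_j,Yf_i\rangle$ are Hermitian, and $\eta^u_{ij}=u_1X_{ij}s_j+u_2s_iY_{ij}$. We insert this in \eqref{eq:CQ}, symmetrize in $(i,j)$ and use $s_i^2+s_j^2=2s_is_jk_{ij}$. Writing $e=(i,j)$ and $w_e=s_is_j$, we find
\begin{align*}
C_{11}&=\sum_ew_ek_e|X_e|^2,& C_{22}&=\sum_ew_ek_e|Y_e|^2,& C_{12}&=\sum_ew_e\re(X_e\overline{Y_e}),\\
Q_{11}&=\sum_ew_eb_e|X_e|^2,& Q_{22}&=\sum_ew_eb_e|Y_e|^2,& Q_{12}&=\sum_ew_eb_ek_e\re(X_e\overline{Y_e}).
\end{align*}
Put $p_e=w_e|X_e||Y_e|$. As functions of $|\theta_e|$, $k_e$ is increasing and $b_e$ is decreasing. Hence
$$\sum_ep_ek_e\sum_ep_eb_e-\sum_ep_e\sum_ep_eb_ek_e=-\frac12\sum_{e,e'}p_ep_{e'}(k_e-k_{e'})(b_e-b_{e'})\geq0.$$
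Together with the Cauchy--Schwarz inequality, this yields
\begin{align*}
C_{22}Q_{11}+C_{11}Q_{22}&\geq2\sqrt{C_{11}C_{22}}\sqrt{Q_{11}Q_{22}}\geq2\sum_ep_ek_e\sum_ep_eb_e\\
&\geq2\sum_ep_e\sum_ep_eb_ek_e\geq2C_{12}Q_{12}.
\end{align*}
The difference of the extreme terms is $\det C\,\Tr[C^{-1}Q]$, which proves the first claim.

We return to the given pair $\xi$ and choose an orthonormal basis of $\RR^2$ in which $C=\mathrm{diag}(c_1,c_2)$. From \eqref{eq:CQ} and $b_{ij}\leq1$ we have $|u^TQu|\leq u^TCu$. So $Q_{aa}=c_a\tau_a$ with $|\tau_a|\leq1$, where we set $\tau_a=1$ if $c_a=0$. Then $\tau_1+\tau_2\geq0$: this is the first claim if $C$ is invertible, and it is obvious otherwise. It follows that
$$\Tr Q\geq\sum_a(c_a-1)\tau_a\geq-\sum_a|c_a-1|.\qedhere$$
\end{proof}

\begin{prop}\label{prop:finite}
For every unit vector $\psi$ and all $t\geq0$,
\begin{equation}\label{eq:integrated}
\EE[\cE(\psi(t))]\leq\cE(\psi)+\frac12\int_0^t\omega(r)\,dr,\qquad\text{where }\ \omega(r)=\EE\big[\|C_{\psi(r)}-I\|_1\big].
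\end{equation}
\end{prop}

\begin{proof}
Both sides are continuous in $\psi$, so we may assume that $\psi$ is an invertible matrix. The real analytic function $r\mapsto\det(e^{-r|\xi|^2/4}\psi)$ does not vanish at $0$, so it has finitely many zeros in $[0,t]$. The operator $e^{y\cdot\xi/2}$ is a tensor product of two invertible operators. Hence, for $r$ away from these zeros, $v=M_r(y)\psi$ is invertible for all $y$, and the norms of $v$ and $v^{-1}$ grow at most exponentially in $|y|$, locally uniformly in $r$. The same growth bound then holds for $\Phi(v)$ and its derivatives of order at most two in $(r,y)$.

We can thus differentiate \eqref{eq:change}, use the heat equation for the density of $\gamma_r$ and integrate by parts. By Lemmas \ref{lem:drift} and \ref{lem:key},
$$\frac d{dr}\EE[\cE(\psi(r))]=-\frac12\EE[\Tr Q_{\psi(r)}]\leq\frac12\omega(r),$$
except at finitely many points. The function $r\mapsto\EE[\cE(\psi(r))]$ is continuous on $[0,t]$, because the trajectory is continuous and $\cE$ is continuous and bounded. Integration gives \eqref{eq:integrated}.
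\end{proof}

Neither the dimension nor the matrix $Q$ appears in \eqref{eq:integrated}. This allows us to pass to infinite dimension without differentiating the entropy there.

\subsection{Unbounded observables}

\begin{thm}\label{thm:ent}
Let $\cH_A$, $\cH_B$ be arbitrary and let $\psi$ be a unit vector with $\cE(\psi)<\infty$. Let $\xi$ be either a local pair normalized in $\psi$, or a single observable of one party. Then
$$\limsup_{t\downarrow0}\frac{\EE[\cE(\psi(t))]-\cE(\psi)}{t}\leq0.$$
\end{thm}

\begin{proof}
If $\xi$ is an observable of one party, then by \eqref{eq:moments} the marginal of the other party is preserved on average. Concavity of $S$ gives $\EE[\cE(\psi(t))]\leq\cE(\psi)$.

Let now $\xi$ be a normalized local pair. We first extend \eqref{eq:integrated} to this case. Choose Borel functions $g_N:\RR\to\RR$ taking finitely many values, with $|g_N(x)|\leq|x|$ and $g_N(x)\to x$. Let $\xi^N$ be the local pair built from $g_N(X)$ and $g_N(Y)$ with the same $2\times2$ matrix as $\xi$. Let $\psi_N$ be the normalized sum of the first $N$ terms of the Schmidt decomposition of $\psi$. Then $\psi_N\to\psi$ and $\cE(\psi_N)\to\cE(\psi)$.

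The truncation is obtained by applying projections $1\otimes P_N$, which commute with $X\otimes1$ and increase to a projection fixing $\psi$, hence fixing $(X\otimes1)\psi$. As $(g_N(X)\otimes1)\psi\to(X\otimes1)\psi$, we get $(g_N(X)\otimes1)\psi_N\to(X\otimes1)\psi$. The truncation is also obtained by projections on the first factor, so the same holds for $Y$. Thus $\xi_a^N\psi_N\to\xi_a\psi$.

The images of the Schmidt vectors of $\psi_N$ under the spectral projections of $g_N(X)$, respectively $g_N(Y)$, span finite dimensional invariant subspaces. We can make their dimensions equal by adding a direct summand on which the observable is zero. Proposition \ref{prop:finite} therefore applies to $(\psi_N,\xi^N)$. We denote the corresponding objects by $M^N_r$ and $\omega_N$.

For fixed $r>0$ and $y$, the operators $M_r^N(y)$ are uniformly bounded and converge strongly to $M_r(y)$. Hence
$$v_N:=M_r^N(y)\psi_N\to v:=M_r(y)\psi\neq0,\qquad \xi^N_av_N=M^N_r(y)\xi_a^N\psi_N\to\xi_av.$$
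The number $\omega_N(r)$ is the $\gamma_r$ integral of the left hand side of
\begin{equation}\label{eq:dom}
\|v_N\|^2\,\big\|C^N_{v_N/\|v_N\|}-I\big\|_1\leq\sum_a\|\xi_a^Nv_N\|^2+2\|v_N\|^2,
\end{equation}
where $C^N$ is the covariance matrix of $\xi^N$. Both sides converge pointwise in $y$. By \eqref{eq:moments}, the integral of the right hand side is $\sum_a\|\xi^N_a\psi_N\|^2+2$. It tends to $4$, which is the integral of the pointwise limit. The generalized dominated convergence theorem gives $\omega_N(r)\to\omega(r)$, and the $\omega_N$ are uniformly bounded. So the right hand side of \eqref{eq:integrated} passes to the limit. For the left hand side we use \eqref{eq:change}, the lower semicontinuity of $\cE$ and Fatou's lemma. This proves \eqref{eq:integrated} for $(\psi,\xi)$.

It remains to see that $\omega(r)\to0$ as $r\to0$. Substitute $y=\sqrt r\,x$, with $x$ of law $\gamma_1$. The operators $M_r(\sqrt r\,x)$ are bounded by $e^{|x|^2/4}$ and tend strongly to $1$. So $v\to\psi$ and $\xi_av\to\xi_a\psi$ for each $x$. Consider \eqref{eq:dom} without the index $N$. Its left hand side tends to $\|C_\psi-I\|_1=0$. Its right hand side tends to $4$ and has integral $4$ for all $r$. The same convergence theorem concludes the proof.
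\end{proof}

In the next section this theorem is applied to quadratures of a bosonic system.

\section{Collapse onto Gaussian states}

\subsection{Bosonic systems}

Consider $n$ modes with quadratures $R=(q_1,p_1,\ldots,q_n,p_n)$. We normalize them by
$$[R_j,R_k]=2i\Omega_{jk},\qquad\Omega=\bigoplus_{j=1}^n\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
and we write $R(z)=z\cdot R$ for $z\in\RR^{2n}$. A state has \textit{finite energy} if its mean number of photons is finite. It then has a mean vector $m$ and a covariance matrix $V$, such that $R(z)$ has mean $z\cdot m$ and variance $z^TVz$. The vacuum has $V=I$. For a real symmetric matrix $h>0$, the operator
$$H_h=\sum_{j,k}h_{jk}R_jR_k$$
is positive and has compact resolvent. Its expectation is finite exactly on states of finite energy, where it equals $\Tr[hV]+m^Thm$. Expectations of semibounded operators are always understood as quadratic forms, with value $+\infty$ outside the form domain.

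We use the following standard facts \cite{HolBook,Ser}.
\begin{itemize}
\item[(G1)] Covariance matrices are the real symmetric matrices with $V+i\Omega\geq0$. They can be written $V=\Sigma D\Sigma^T$, with $\Sigma\Omega\Sigma^T=\Omega$, $D=\bigoplus_j\nu_jI_2$ and $\nu_j\geq1$. The symplectic matrix $\Sigma$ is implemented by a Gaussian unitary. Each pair $(m,V)$ belongs to a unique Gaussian state, which is pure if and only if $D=I$.
\item[(G2)] Among the states with covariance matrix $V$, the Gaussian ones have the largest entropy. This entropy $g(V)$ is finite, continuous and concave in $V$.
\item[(G3)] If $\Gamma\leq V$ are covariance matrices, a Gaussian state with covariance $V$ is a mixture of displaced copies of a Gaussian state with covariance $\Gamma$. The displacement has a Gaussian law with covariance $V-\Gamma$.
\end{itemize}
We denote by $\cG=\{\Gamma\geq0:\Gamma\Omega\Gamma=\Omega\}$ the set of covariance matrices of pure Gaussian states. It is closed, and its elements have determinant $1$. The centered Gaussian vector with covariance $\Gamma$ is $\psi_\Gamma$. From (G1),
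\begin{equation}\label{eq:uncertainty}
V-\Omega V^{-1}\Omega^T=\Sigma(D-D^{-1})\Sigma^T\geq0,\quad\text{with equality if and only if }V\in\cG.
\end{equation}
A centered state with $V\leq I$ contains no photon, so it is the vacuum. Consequently any state whose covariance matrix lies in $\cG$ is pure and Gaussian. For the same reason,
\begin{equation}\label{eq:split}
\widetilde\Gamma\in\cG,\quad\widetilde\Gamma\leq V\oplus I\quad\Longrightarrow\quad\widetilde\Gamma=\Gamma\oplus I\ \text{ with }\Gamma\in\cG,\ \Gamma\leq V.
\end{equation}

\subsection{Covariance matrix evolution}

Measuring quadratures has two effects on the covariance matrix. The back action increases it, and the conditioning on the record decreases it. In the following statement the modes may be entangled with any other system.

\begin{prop}\label{prop:cov}
Let $\psi$ be a unit vector in which the modes have finite energy, mean zero and covariance matrix $V$. Let $z_1,\ldots,z_k$ satisfy $z_a^T\Omega z_b=0$ and $z_a^TVz_b=\delta_{ab}$. In the QND measurement of $\xi_a=R(z_a)$, the modes keep a finite energy, and their covariance matrix $V(t)$ in $\psi(t)$ satisfies
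$$\EE[V(t)]\leq V+t\sum_a(\Omega z_a)(\Omega z_a)^T-\frac t{1+t}\sum_a(Vz_a)(Vz_a)^T.$$
\end{prop}

\begin{proof}
Fix $w\in\RR^{2n}$ and $t>0$. Put $\kappa_a=w^T\Omega z_a$ and $M=M_t(y)$. The Weyl relations give $e^{irR(w)}\xi_ae^{-irR(w)}=\xi_a-2r\kappa_a$. Since $M$ is a Schwartz function of $\xi$, we can differentiate $e^{irR(w)}M\psi$ at $r=0$. Thus $M\psi$ is in the domain of $R(w)$ and
\begin{equation}\label{eq:comm}
R(w)M\psi=MR(w)\psi+i\,\kappa\cdot(y-t\xi)M\psi.
\end{equation}
Taking the squared norm and using \eqref{eq:moments},
$$\EE\big[\|R(w)\psi(t)\|^2\big]=w^TVw+t|\kappa|^2.$$
Let $m(t)=\langle\psi(t),R(w)\psi(t)\rangle$. By \eqref{eq:comm}, $\langle M\psi,R(w)M\psi\rangle=\re\langle M^2\psi,R(w)\psi\rangle$. Using \eqref{eq:moments} again,
$$\EE[m(t)y_a(t)]=t\re\langle\xi_a\psi,R(w)\psi\rangle=t\,z_a^TVw.$$
On the other hand $y(t)=t\Upsilon+W(t)$ gives $\EE[y_a(t)y_b(t)]=(t^2+t)\delta_{ab}$. Bessel's inequality yields
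$$\EE[m(t)^2]\geq\frac t{1+t}\sum_a(z_a^TVw)^2.$$
The claim follows from $w^TV(t)w=\|R(w)\psi(t)\|^2-m(t)^2$.
\end{proof}

\subsection{Identification of the minimizers}

From now on the modes are divided into two groups $A$ and $B$, and $\RR^{2n}=Z_A\oplus Z_B$ accordingly. For $\Gamma\in\cG$ with $A$ block $\Gamma_A$, we put $s(\Gamma)=\cE(\psi_\Gamma)=g(\Gamma_A)$. For $h>0$ we define
\begin{equation}\label{eq:f}
f(h)=\min_{\Gamma\in\cG}\big(s(\Gamma)+\Tr[h\Gamma]\big).
\end{equation}
The minimum exists because $s$ is continuous and nonnegative and the sublevel sets are compact.

We also give the two parties arbitrary additional systems $A'$ and $B'$. Entanglement always refers to the cut $AA'|BB'$. Let $G$ be a self-adjoint operator on $\cH_{A'}\otimes\cH_{B'}$, bounded from below and with compact resolvent. On the unit vectors of the whole system we consider
$$F(\psi)=\cE(\psi)+\langle\psi,H_h\psi\rangle+\langle\psi,G\psi\rangle.$$

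\begin{thm}\label{thm:min}
Assume that $F$ is not identically $+\infty$. Then $F$ attains its minimum, and every minimizer has the form $\psi_\Gamma\otimes\phi$ with $\Gamma\in\cG$ and $\phi\in\cH_{A'}\otimes\cH_{B'}$. In particular
\begin{equation}\label{eq:minF}
\min F=f(h)+\inf_{\|\phi\|=1}\big(\cE(\phi)+\langle\phi,G\phi\rangle\big).
\end{equation}
\end{thm}

\begin{proof}
The operator $H_h\otimes1+1\otimes G$ is bounded from below and has compact resolvent. The sublevel sets of its quadratic form in the unit sphere are thus compact in norm. As $F$ is lower semicontinuous and $\cE\geq0$, a minimizer exists.

Let $\psi$ be any minimizer and let $V$ be its covariance matrix. A displacement of the modes is a product of local unitaries and does not act on $A'B'$. It changes $F$ only through the term $m^Thm$. So $\psi$ has mean zero, and every unit vector $\psi'$ of finite energy, with covariance matrix $V'$, satisfies
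\begin{equation}\label{eq:compare}
\cE(\psi')+\Tr[hV']+\langle\psi',G\psi'\rangle\geq\cE(\psi)+\Tr[hV]+\langle\psi,G\psi\rangle.
\end{equation}

We equip $\RR^{2n}$ with the scalar product $z^TVz'$. By the singular value decomposition, there are orthonormal bases $(x_j)$ of $Z_A$ and $(x'_j)$ of $Z_B$ such that $x_j^TVx'_l=0$ for $j\neq l$. Then $\RR^{2n}$ is the orthogonal sum of the planes $\mathrm{span}(x_j,x_j')$, $j\leq\min(\dim Z_A,\dim Z_B)$, and of the lines spanned by the remaining basis vectors.

Take one of these subspaces and an orthonormal basis $(z_a)$ of it. The form $\Omega$ vanishes on it, since $x_j^T\Omega x_j'=0$. The family $\xi_a=R(z_a)$ is normalized in $\psi$. It is a local pair in the case of a plane, and an observable of one party in the case of a line. Both Theorem \ref{thm:ent} and Proposition \ref{prop:cov} therefore apply to its QND measurement. Moreover $M_t(y)$ does not act on $A'B'$, so \eqref{eq:moments} gives $\EE[\langle\psi(t),G\psi(t)\rangle]=\langle\psi,G\psi\rangle$. We take $\psi'=\psi(t)$ in \eqref{eq:compare}, average, divide by $t$ and let $t\downarrow0$. This gives
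$$\sum_a\Tr\big[h\big(\Omega z_az_a^T\Omega^T-Vz_az_a^TV\big)\big]\geq0.$$

We now add these inequalities over all the subspaces. Together the vectors $z_a$ form an orthonormal basis for $V$, so the matrices $z_az_a^T$ add up to $V^{-1}$. Hence
$$\Tr\big[h\big(\Omega V^{-1}\Omega^T-V\big)\big]\geq0.$$
Since $h>0$, \eqref{eq:uncertainty} forces $V\in\cG$. The marginal of $\psi$ on $AB$ is then the pure state $\psi_V$, and $\psi=\psi_V\otimes\phi$. Formula \eqref{eq:minF} follows because $\cE$ is additive on such products.
\end{proof}

\subsection{Uniqueness and duality}

\begin{definition}[\cite{WGKWC}]
The Gaussian entanglement of formation of a covariance matrix $V$ is
$$E_G(V)=\min\{s(\Gamma):\ \Gamma\in\cG,\ \Gamma\leq V\}.$$
\end{definition}

The set of admissible $\Gamma$ is compact, and it contains $\Sigma\Sigma^T$ by (G1). To pass from the penalty $\Tr[h\Gamma]$ to the constraint $\Gamma\leq V$, we need the following consequence of Theorem \ref{thm:min}.

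\begin{lem}\label{lem:unique}
For each $h>0$, the minimum in \eqref{eq:f} is attained at a single point $\Gamma(h)$. The function $f$ is differentiable, with gradient $\Gamma(h)$.
\end{lem}

\begin{proof}
Theorem \ref{thm:min} with trivial $A'$ and $B'$ shows that $f(h)$ is the minimum of $\cE(\phi)+\langle\phi,H_h\phi\rangle$ over all unit vectors. We next take for $A'B'$ a copy of $AB$, with quadratures $R'$, and for $G$ the copy of $H_h$. By \eqref{eq:minF}, $\min F=2f(h)$.

Let $\Gamma_1$ and $\Gamma_2$ attain \eqref{eq:f}. Apply to $\psi_{\Gamma_1}\otimes\psi_{\Gamma_2}$ the balanced beam splitters
$$(R,R')\mapsto\frac1{\sqrt2}(R+R',R'-R).$$
They form a unitary on $AA'$ times a unitary on $BB'$, so the entanglement remains $s(\Gamma_1)+s(\Gamma_2)$. The new vector is centered, and both copies have covariance matrix $\bar\Gamma=(\Gamma_1+\Gamma_2)/2$. The value of $F$ on it is therefore $2f(h)$. It is a minimizer, and Theorem \ref{thm:min} gives $\bar\Gamma\in\cG$. Thus $\det\bar\Gamma=\det\Gamma_1=\det\Gamma_2=1$. Strict concavity of $\ln\det$ implies $\Gamma_1=\Gamma_2$.

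The map $h\mapsto\Gamma(h)$ is locally bounded, since $\Tr[h\Gamma(h)]\leq f(h)\leq\Tr h$. As $h'\to h$, every limit point of $\Gamma(h')$ is a minimizer for $h$, so this map is continuous. The last claim then follows from
$$\Tr[(h'-h)\Gamma(h')]\leq f(h')-f(h)\leq\Tr[(h'-h)\Gamma(h)].\qedhere$$
\end{proof}

\begin{prop}\label{prop:dual}
For every covariance matrix $V$,
$$E_G(V)=\sup_{h>0}\big(f(h)-\Tr[hV]\big).$$
In particular $E_G$ is convex.
\end{prop}

\begin{proof}
Call $E_*$ the supremum. If $\Gamma\in\cG$ and $\Gamma\leq V$, then $f(h)\leq s(\Gamma)+\Tr[hV]$. So $E_*\leq E_G(V)$.

For $\varepsilon>0$, consider on the cone $h>0$ the function
$$f(h)-\Tr[hV]-\varepsilon(\Tr h-\ln\det h).$$
It is at most $E_*-\varepsilon(\Tr h-\ln\det h)$, so it tends to $-\infty$ at the boundary of the cone and at infinity. It has a maximum point $h$. By Lemma \ref{lem:unique}, at this point
$$\Gamma(h)=V+\varepsilon I-\varepsilon h^{-1}\leq V+\varepsilon I,$$
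and therefore
$$s(\Gamma(h))=f(h)-\Tr[h\Gamma(h)]=f(h)-\Tr[hV]-\varepsilon\Tr h+2n\varepsilon\leq E_*+2n\varepsilon.$$
As $\varepsilon\to0$ these matrices have a limit point $\Gamma\in\cG$. It satisfies $\Gamma\leq V$ and $s(\Gamma)\leq E_*$.
\end{proof}

We now have all that is needed to treat mixed states and channels.

\section{Gaussian optimality and additivity}

\subsection{Entanglement of formation}

The entanglement of formation of a bipartite state is
$$E_F(\rho)=\inf\Big\{\int\cE(\psi)\,\pi(d\psi):\ \int|\psi\rangle\langle\psi|\,\pi(d\psi)=\rho\Big\},$$
where $\pi$ runs over Borel probability measures on pure states. This function is convex and lower semicontinuous for the trace norm, in any dimension \cite{Shi}. It is thus the supremum of its continuous affine minorants, that is,
\begin{equation}\label{eq:EFdual}
E_F(\rho)=\sup\big\{\Tr[\rho O]:\ O=O^*\text{ bounded},\ \langle\phi,O\phi\rangle\leq\cE(\phi)\text{ for all unit }\phi\big\}.
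\end{equation}
The entanglement cost $E_C(\rho)$ is the least rate of maximal entanglement from which many copies of $\rho$ can be prepared, with vanishing error, by local operations and classical communication. If one marginal of $\rho$ has finite entropy, then $E_C(\rho)=\lim_\ell E_F(\rho^{\otimes\ell})/\ell$. This is proved in \cite{HHT} in finite dimension and in \cite{YKHL} in general. All rates are expressed in nats.

Our main result is the following.

\begin{thm}\label{thm:EF}
Let $A$ and $B$ consist of finitely many modes and let $A'$, $B'$ be arbitrary systems. Let $\rho$ be a state of $AA'BB'$. Assume that its marginal on $AB$ has finite energy and covariance matrix $V$, and let $\rho'$ be its marginal on $A'B'$. Then
\begin{equation}\label{eq:main}
E_F(\rho)\geq E_G(V)+E_F(\rho').
\end{equation}

As a consequence, if $\sigma$ is a Gaussian state of $AB$ with covariance matrix $V$, then
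$$E_C(\sigma)=E_F(\sigma)=E_G(V),$$
and $E_F(\sigma\otimes\rho')=E_F(\sigma)+E_F(\rho')$ for every state $\rho'$ of $A'B'$.
\end{thm}

\begin{proof}
After a displacement, the modes of $AB$ have mean zero in $\rho$. Let $h>0$ and let $O$ be an operator on $A'B'$ admissible in \eqref{eq:EFdual}. Choose $G_0\geq0$ on $A'B'$ with compact resolvent and $\Tr[\rho'G_0]<\infty$. It suffices to take it diagonal in an eigenbasis of $\rho'$, with eigenvalues growing slowly enough. For $\delta>0$, put $G=\delta G_0-O$. The infimum in \eqref{eq:minF} is then nonnegative. Hence every unit vector $\psi$ satisfies
$$\cE(\psi)+\langle\psi,H_h\psi\rangle+\delta\langle\psi,G_0\psi\rangle\geq f(h)+\langle\psi,O\psi\rangle.$$
Indeed this is trivial if the left hand side is infinite, and otherwise Theorem \ref{thm:min} applies. Integrating over any decomposition of $\rho$, we get
$$E_F(\rho)\geq f(h)-\Tr[hV]+\Tr[\rho'O]-\delta\Tr[\rho'G_0].$$
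We let $\delta\to0$ and take the suprema over $h$ and $O$. Proposition \ref{prop:dual} and \eqref{eq:EFdual} give \eqref{eq:main}.

Let $\Gamma$ attain $E_G(V)$. By (G3), $\sigma$ is a mixture of displaced copies of $\psi_\Gamma$, which all have entanglement $s(\Gamma)$. So $E_F(\sigma)\leq E_G(V)$, and \eqref{eq:main} with trivial $A'$, $B'$ gives equality. Product decompositions show that $E_F(\sigma\otimes\rho')\leq E_F(\sigma)+E_F(\rho')$, and \eqref{eq:main} is the reverse inequality. By induction $E_F(\sigma^{\otimes\ell})=\ell E_F(\sigma)$. The marginals of $\sigma$ have finite entropy, so $E_C(\sigma)=E_F(\sigma)$.
\end{proof}

\begin{remark}
With trivial $A'$ and $B'$, the theorem also says that Gaussian states have the least entanglement of formation among all states with a given covariance matrix. The general extremality principle of \cite{WGC} does not give this, because it requires strong superadditivity, which $E_F$ does not have on arbitrary states \cite{Has}. For the variant of $E_G$ built on the R\'enyi entropy of order two, additivity was proved in \cite{LHAW}. Our argument concerns the von Neumann entropy only.
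\end{remark}

\subsection{Classical capacity}

Let $\Lambda$ be a channel with output system $A$, and let $\Lambda(\rho)=\Tr_B[U\rho U^*]$ be a Stinespring representation. If $S(\Lambda(\rho))<\infty$, the largest Holevo information of an ensemble with average $\rho$ is
\begin{equation}\label{eq:MSW}
\chi_\Lambda(\rho)=S(\Lambda(\rho))-\inf_\pi\int S\big(\Lambda(|\psi\rangle\langle\psi|)\big)\,\pi(d\psi)=S(\Lambda(\rho))-E_F(U\rho U^*),
\end{equation}
where $\pi$ runs over the decompositions of $\rho$. The second equality is the correspondence of \cite{MSW}. It holds because every decomposition of $U\rho U^*$ is carried by the range of $U$.

A Gaussian channel acts on covariance matrices by an affine map $V\mapsto\Lambda[V]=KVK^T+L$. It has a Stinespring isometry which consists in adding finitely many modes in the vacuum and applying a Gaussian unitary \cite{CEGH,HolBook}. We define
$$c_\Lambda(V)=g(\Lambda[V])-\min\{g(\Lambda[\Gamma]):\ \Gamma\in\cG,\ \Gamma\leq V\}.$$
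This is the Holevo information of the best ensemble of the type (G3).

Fix a Hamiltonian $H_h$, $h>0$, on the input modes, and a number $e$ larger than its ground state energy. Let $C(\Lambda,h,e)$ be the classical capacity when the mean input energy per use is at most $e$. By (G2) the output entropy is bounded under this constraint. The coding theorem of \cite{HolCod,HS} then states that
\begin{equation}\label{eq:coding}
C(\Lambda,h,e)=\lim_{\ell\to\infty}\frac1\ell\sup\big\{\chi_{\Lambda^{\otimes\ell}}(\rho):\ \Tr[\rho H_{h\oplus\cdots\oplus h}]\leq\ell e\big\}.
\end{equation}

\begin{thm}\label{thm:cap}
Let $\Lambda$ be a Gaussian channel between finitely many modes and let $\Lambda'$ be an arbitrary channel. Let $\rho$ be a joint input state. Assume that its first marginal has finite energy and covariance matrix $V$, and that its second marginal $\rho'$ satisfies $S(\Lambda'(\rho'))<\infty$. Then
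\begin{equation}\label{eq:chi}
\chi_{\Lambda\otimes\Lambda'}(\rho)\leq c_\Lambda(V)+\chi_{\Lambda'}(\rho'),
\end{equation}
with equality if $\rho$ is the product of a Gaussian state and $\rho'$. Moreover
\begin{equation}\label{eq:cap}
C(\Lambda,h,e)=\max\big\{g(KVK^T+L)-g(K\Gamma K^T+L):\ \Gamma\in\cG,\ \Gamma\leq V,\ \Tr[hV]\leq e\big\}.
\end{equation}
\end{thm}

\begin{proof}
Let $U$ be a Gaussian Stinespring isometry of $\Lambda$, with symplectic matrix $\Sigma$. It sends the covariance matrix $V$ to $\widetilde V=\Sigma(V\oplus I)\Sigma^T$. By \eqref{eq:split}, the pure covariance matrices below $\widetilde V$ are the matrices $\Sigma(\Gamma\oplus I)\Sigma^T$ with $\Gamma\in\cG$ and $\Gamma\leq V$. Their $A$ block is $\Lambda[\Gamma]$. Hence
\begin{equation}\label{eq:c}
c_\Lambda(V)=g(\Lambda[V])-E_G(\widetilde V).
\end{equation}
By (G2) and Proposition \ref{prop:dual}, $c_\Lambda$ is concave.

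Let $U'$ be a Stinespring isometry of $\Lambda'$. Subadditivity of the entropy with (G2), and Theorem \ref{thm:EF}, give respectively
\begin{align*}
S\big((\Lambda\otimes\Lambda')(\rho)\big)&\leq g(\Lambda[V])+S(\Lambda'(\rho')),\\
E_F\big((U\otimes U')\rho(U\otimes U')^*\big)&\geq E_G(\widetilde V)+E_F(U'\rho'U'^*).
\end{align*}
Both are equalities for the product of a Gaussian state and $\rho'$. Subtracting and using \eqref{eq:MSW} and \eqref{eq:c}, we obtain \eqref{eq:chi} and its case of equality.

Let $c^*$ be the right hand side of \eqref{eq:cap}. It is a maximum over a nonempty compact set, and it is also the maximum of $c_\Lambda(V)$ under $\Tr[hV]\leq e$. Let $\rho$ be admissible in \eqref{eq:coding}, let $V_1,\ldots,V_\ell$ be the covariance matrices of its marginals and let $\bar V$ be their average. Then $\Tr[h\bar V]\leq e$. Iterating \eqref{eq:chi} and using concavity,
$$\chi_{\Lambda^{\otimes\ell}}(\rho)\leq\sum_{j=1}^\ell c_\Lambda(V_j)\leq\ell\,c_\Lambda(\bar V)\leq\ell c^*.$$
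Equality holds for the tensor power of the centered Gaussian state with an optimal $V$. So every term of the sequence in \eqref{eq:coding} equals $c^*$.
\end{proof}

The capacity is thus reached by Gaussian modulation of one pure Gaussian state, and entanglement between the inputs of successive uses does not increase it.

\subsection{Quantum discord}

Let $\sigma$ be a Gaussian state of two groups of modes $A$ and $C$. A measurement on $C$ gives an outcome $x$ with law $\pi$ and leaves $A$ in a conditional state $\sigma_{A|x}$. The quantum discord is
$$S(\sigma_C)-S(\sigma)+\inf\int S(\sigma_{A|x})\,\pi(dx),$$
where the infimum is over all positive operator valued measures on $C$. The Gaussian discord of \cite{AD,GP} is defined by allowing only Gaussian measurements. The two were shown to agree on a large family of two mode states in \cite{Pir}. The relation of Koashi and Winter \cite{KoW} reduces the general case to Theorem \ref{thm:EF}.

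We need two more standard facts \cite{BR,Ser}. First, Gaussian unitaries on each side bring a bipartite pure Gaussian state to a product of vacuum modes and of a state with covariance matrix
$$\begin{pmatrix}D&J\\J&D\end{pmatrix},\qquad D=\bigoplus_j\nu_jI_2,\quad J=\bigoplus_j\sqrt{\nu_j^2-1}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\nu_j>1.$$
Second, each covariance matrix $T$ defines a Gaussian measurement of the second half of this state, formed by the displaced Gaussian states with covariance $T$. For every outcome it leaves the first half in a Gaussian state with covariance matrix $D-J(D+T)^{-1}J$.

\begin{prop}
The discord of every Gaussian state of finitely many modes equals its Gaussian discord.
\end{prop}

\begin{proof}
Take a Gaussian purification of $\sigma$ on $ABC$, and let $V$ be the covariance matrix of its marginal $\sigma_{AB}$. A measurement on $C$ gives conditional states $\sigma_{AB|x}$ with average $\sigma_{AB}$. If $O$ is admissible in \eqref{eq:EFdual}, the spectral decomposition of $\sigma_{AB|x}$ and the concavity of $S$ give $\Tr[\sigma_{AB|x}O]\leq S(\sigma_{A|x})$. Integrating, taking the supremum over $O$ and using Theorem \ref{thm:EF}, we get
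$$\int S(\sigma_{A|x})\,\pi(dx)\geq E_F(\sigma_{AB})=E_G(V).$$

Since $g$ is continuous, it remains to show that each $\Gamma\in\cG$ with $\Gamma\leq V$ is a limit of conditional covariance matrices of $AB$ under Gaussian measurements on $C$. This property is invariant under Gaussian unitaries on $AB$ and on $C$, so we use the above normal form for the cut $AB|C$. By \eqref{eq:split} we can discard the vacuum modes and assume $V=D>I$. For $0<\varepsilon<1$ the matrix $\Gamma_\varepsilon=\Gamma^{1-\varepsilon}$ belongs to $\cG$, and
$$\Gamma_\varepsilon\leq(1-\varepsilon)\Gamma+\varepsilon I<D.$$
Put $T=J(D-\Gamma_\varepsilon)^{-1}J-D$. From $\Gamma_\varepsilon\geq i\Omega$ we have $0<D-\Gamma_\varepsilon\leq D-i\Omega$. Since $(D-i\Omega)^{-1}=(D^2-I)^{-1}(D+i\Omega)$ and $J\Omega=-\Omega J$, it follows that
$$T\geq J(D-i\Omega)^{-1}J-D=-i\Omega.$$
So $T$ is a covariance matrix. The corresponding measurement has conditional covariance matrix $\Gamma_\varepsilon$, which tends to $\Gamma$ as $\varepsilon\to0$.
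\end{proof}

\end{document}
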